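# The minimax risk of log-concave density estimation in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how the cost of estimating a log-concave density on $\mathbb R^d$ grows with the dimension. Existing guarantees require $d^{\Omega(d)}$ observations, as does the maximum likelihood estimator, whereas the known lower bounds are only exponential in $d$. We show that the minimax risk, in both total variation and squared Hellinger distance, is of exact order $n^{-2/d}$ with universal constants whenever $(C\log d)^d\le n\le 2^{d^2}$. The same holds for estimating a convex body from uniform samples. The proof uses affine equivariance to pass to a standardized class, whose metric entropy we bound by means of a diffusion associated with an optimal transport map. The resulting estimators also yield a posterior contraction theorem with no entropy condition and no dimensional constants.

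## 1 Introduction

Log-concavity is a nonparametric restriction that involves neither a smoothness parameter nor a choice of coordinates. It is satisfied by Gaussian distributions, by products of exponential or logistic distributions and by the uniform distribution on any convex body. The class admits a maximum likelihood estimator (MLE) in every dimension [9] and has become a central model in shape-constrained inference; see [29] for a recent survey.

For fixed $d$, the rates of convergence are well understood. Kim and Samworth [18] and Kur, Dagan and Rakhlin [22] showed that for $d\ge2$ the minimax squared Hellinger risk is $n^{-2/(d+1)}$ up to logarithmic factors, and that the MLE attains it. In total variation the corresponding rate is $n^{-2/(d+4)}$ [22]. The upper bounds contain constants depending on $d$. These matter greatly, since a factor $d$ in the risk multiplies the required sample size by about $d^{d/2}$.

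Much less is known about this dependence. Diakonikolas, Kane and Stewart [11] showed that $O(d/\varepsilon)^{(d+5)/2}\log^2(1/\varepsilon)$ observations suffice for accuracy $\varepsilon$ in total variation, and the bound for the MLE in [6] also grows like $d^{\Theta(d)}$. In the other direction, Goyal and Rademacher [16] proved that learning a convex body to constant accuracy requires $2^{\Omega(\sqrt d)}$ observations. This was improved to $2^{\Omega(d)}$ in [22], through a risk lower bound $cn^{-2/(d+1)}$ with universal $c$. To our knowledge it has remained open, even for convex bodies, whether the factor $d$ separating the upper and lower risk bounds is necessary.

We show that it is not. For all sample sizes between $(C\log d)^d$ and $2^{d^2}$, we determine the minimax risk up to a universal constant. In particular, $\exp\{O(d\log\log d)\}$ observations suffice for any fixed accuracy, while the MLE requires $\exp\{\Omega(d\log d)\}$.

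Our approach follows Mariucci, Ray and Szabó [25], who studied Bayesian log-concave density estimation on $\mathbb R$. Building on [18], they used affine equivariance to turn an entropy bound for moment-restricted densities into an exponential inequality valid over the whole class, and from this they built plug-in tests as in [15]. In high dimensions two parts of this argument must be replaced. The MLE is too inaccurate, so we use equivariant selection rules instead. The available entropy bounds are too large, and most of our work goes into proving a new one.

For this we approximate convex sets using the low spectrum of a diffusion, as Klivans, O'Donnell and Servedio [20] did in Gaussian space. Our diffusion comes from the Hessian metrics studied by Kolesnikov [21] and Klartag [19], and its choice was suggested by Fathi's construction of Stein kernels [13]. It is effective only near a known reference body. We therefore grow the reference body by factors $1+1/d$, in the manner of volume algorithms [12], and show that the errors made along the way are corrected at later stages.

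Section 2 states the results and Section 3 discusses their scope. Section 4 contains the statistical arguments and Section 5 the geometric ones.

*Notation:* We write $h^2(f,g)=\int(\sqrt f-\sqrt g)^2$, so that $h^2(f,g)\le\|f-g\|_1$. The Euclidean unit ball is $\mathbb B$. For a convex body $K$, $|K|$ is its volume and $\mu_K$ denotes both the uniform distribution on $K$ and its density. If $0$ is interior to $K$, then $\|\cdot\|_K$ is its gauge and $K^\circ$ its polar. We assume $d\ge16$ throughout. The letters $c,C$ denote positive universal constants that may change from line to line.

## 2 Main Results

Let $\mathcal F$ be the class of upper semi-continuous log-concave densities on $\mathbb R^d$, and let $\mathcal U\subset\mathcal F$ consist of the uniform densities on convex bodies. We observe $X_1,\dots,X_n$ drawn independently from some $f\in\mathcal F$.

**Theorem 1.** *There are universal constants $c,C>0$ such that, whenever*
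$$(C\log d)^d\le n\le 2^{d^2},\tag{1}$$
*we have*
$$c\,n^{-2/d}\le\inf_{\hat f}\sup_{f\in\mathcal U}E_f\,h^2(\hat f,f)\le\inf_{\hat f}\sup_{f\in\mathcal F}E_f\|\hat f-f\|_1\le C\,n^{-2/d}.$$

Thus the two classes have the same minimax risk, up to universal constants, under either loss. The exponents $2/d$, $2/(d+1)$ and $2/(d+4)$ give equivalent rates in the range (1). The lower bound is due to [22], and we include a short proof for completeness. The upper bound is new.

**Corollary 1.** *Let $n(d,\varepsilon)$ be the smallest sample size for which the minimax $L^1$-risk over $\mathcal F$ is at most $\varepsilon$. For $2^{-d}\le\varepsilon\le1$,*
$$(c/\varepsilon)^{d/2}\le n(d,\varepsilon)\le(C/\varepsilon)^{d/2}+(C\log d)^d .$$

The two sides agree, up to the constant in the base, as soon as $\varepsilon\le(\log d)^{-2}$.

**Remark 1.** A classical argument shows that the MLE does not achieve this, because it is supported on the convex hull of the data. Take $f=\mu_{\mathbb B}$. A point $x$ lies in the hull only if some observation falls in $\{y\in\mathbb B:\langle y,x\rangle\ge|x|^2\}$, a set of probability at most $(1-|x|^2)^{d/2}$. Every $x$ with $1-|x|^2\le(2n)^{-2/d}$ is therefore missed with probability at least $1/2$. Integrating over these $x$, the squared Hellinger risk of the MLE is at least $c\min(1,d\,n^{-2/d})$.

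Our estimators concentrate exponentially, which gives a high-dimensional counterpart of Theorem 1 of [25].

**Theorem 2.** *Assume (1). Let $\Pi$ be a prior on $\mathcal F$, let $f_0\in\mathcal F$ and suppose that for some $\varepsilon\ge n^{-1/d}$,*
$$\Pi\Big(f:\int f_0\log\frac{f_0}f\le\varepsilon^2,\ \int f_0\Big(\log\frac{f_0}f\Big)^2\le\varepsilon^2\Big)\ge e^{-n\varepsilon^2}.$$
*Then $E_{f_0}\Pi\big(h(f,f_0)>M\varepsilon\mid X_1,\dots,X_n\big)\le C/(n\varepsilon^2)$ for a universal constant $M$.*

Both theorems rest on an entropy bound under moment restrictions. For $R\ge2$, let $\mathcal F_R$ consist of those $f\in\mathcal F$ whose mean has norm at most $R$ and whose covariance matrix has eigenvalues in $[R^{-2},R^2]$.

**Theorem 3.** *For $4^{-d}\le\varepsilon\le1$, the class $\mathcal F_R$ has an $\varepsilon$-net $\mathcal N\subset\mathcal F_R$ in $L^1$ with*
$$\log\#\mathcal N\le\big(C\log^2d+C/\varepsilon\big)^{d/2}+C^d\log R .$$

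We deduce this from a statement about convex bodies. For an origin-symmetric convex body $D$, set
$$\mathcal K(D)=\{K\text{ a convex body}:\ D\subset K\subset3dD,\ |K|\le5^d|D|\}.$$

**Proposition 1.** *For $8^{-d}\le\varepsilon\le1$, the family $\mathcal K(D)$ can be partitioned into at most $\exp\{(C\log^2d+C/\varepsilon)^{d/2}\}$ classes, within each of which $\|\mu_K-\mu_{K'}\|_1\le\varepsilon$.*

The usual route to such bounds goes through uniform approximation of the boundary [4], and it cannot give Proposition 1. Constant relative accuracy in volume corresponds to accuracy $1/d$ in the radial direction, and the ball has $(cd)^{(d-1)/2}$ disjoint caps of height $1/d$. We must therefore allow the approximation to fail on a small exceptional set. Controlling these sets is the main difficulty in Section 5.

## 3 Discussion

We have determined the minimax risk in the range (1), where the MLE loses a factor of up to $d$. Some questions remain outside this range. For a small fixed accuracy, Corollary 1 places the sample complexity between $e^{cd}$ and $e^{Cd\log\log d}$, and we have not closed this gap. The extra factor arises only in Lemma 3, which needs exceptional sets of probability polynomially small in $d$. For $n>2^{d^2}$ the two losses begin to have different rates, and we do not identify the dimensional constants there.

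Our estimators search over a very large finite list and are not intended for computation. It would be interesting to find a practical estimator attaining the rate in Theorem 1, or a natural prior satisfying the condition of Theorem 2 with $\varepsilon$ of order $n^{-1/d}$.

## 4 Proofs

We use the following standard facts.

* **(F1)** A log-concave density on $\mathbb R^k$ with mean zero and identity covariance is bounded by $2^{8k}k^{k/2}$, and by $1$ if $k=1$ [23].
* **(F2)** A convex body $K$ with barycentre $0$ satisfies $K\subset-dK$ (Minkowski) and $|K\cap-K|\ge2^{-d}|K|$ [26].
* **(F3)** If $\mu_K$ has mean zero and identity covariance, then $K\subset(d+1)\mathbb B$ [17].

**Lemma 1.** *Under (1), there are estimators $\hat f,\tilde f$ such that for every $f\in\mathcal F$,*
$$P_f\big(\|\hat f-f\|_1>x\big)\le2e^{-cnx^2}\quad\text{for }x\ge Cn^{-2/d},$$
$$P_f\big(h(\tilde f,f)>x\big)\le2e^{-cnx^2}\quad\text{for }x\ge Cn^{-1/d}.$$

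*Proof.* Put $\varepsilon=C_1n^{-2/d}$ and $R=(32d)^d$. Choose first $C_1$ and then the constant in (1) sufficiently large. Then $4^{-d}\le\varepsilon\le(\log d)^{-2}$, and Theorem 3 gives an $\varepsilon$-net $\mathcal N$ of $\mathcal F_R$ with
$$\log\#\mathcal N+(d+1)\log n\le16^{-d}n\le n\varepsilon^2 .$$

We let the data supply the coordinates, as in the compression schemes of [1]. For each ordered $(d+1)$-tuple of distinct observations among the first $\lfloor n/2\rfloor$, let $T$ be the affine map sending $0,e_1,\dots,e_d$ to that tuple. Let $\mathcal G$ consist of the push-forwards of the members of $\mathcal N$ under all these maps. Then $\log\#\mathcal G\le n\varepsilon^2$. We claim that, with probability at least $1-e^{-cn}$,
$$\min_{g\in\mathcal G}\|g-f\|_1\le\varepsilon.\tag{2}$$

The list $\mathcal G$ is affine equivariant and the loss is affine invariant, so we may assume that $f$ has mean zero and identity covariance. Scan the observations in order. Accept one if it has norm at most $2\sqrt d$ and lies at distance at least $1/8$ from the affine hull of those already accepted. Until $d+1$ have been accepted, this hull lies in a hyperplane. Markov's inequality and (F1), applied to a one-dimensional marginal, then show that each observation is accepted with conditional probability at least $1/2$.

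We thus obtain $d+1$ points with probability at least $1-e^{-cn}$. The linear part of the associated map $T$ has norm at most $4d$ and determinant at least $8^{-d}$ in absolute value. Its inverse therefore has norm at most $8^d(4d)^{d-1}$. Hence $T^{-1}$ pushes $f$ into $\mathcal F_R$, which proves (2).

Now condition on $\mathcal G$ and use the remaining observations, with empirical measure $\mathbb P$. The minimum distance estimator [10, Theorem 6.3] satisfies
$$\|\hat f-f\|_1\le3\min_{g\in\mathcal G}\|g-f\|_1+4\max_{g,g'\in\mathcal G}\big|(\mathbb P-P_f)(g>g')\big| ,$$
so the first assertion follows from Hoeffding's inequality and a union bound. Birgé's selection by pairwise tests [3] gives $\tilde f\in\mathcal G$ with $P_f(h(\tilde f,f)>x)\le\#\mathcal G\,e^{-cnx^2}$ for $x\ge C\min_{g\in\mathcal G}h(g,f)$. On the event (2) this minimum is at most $\sqrt\varepsilon$, which gives the second assertion. In both cases the failure probability of (2) is absorbed, since only $x\le2$ matters. ∎

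*Proof of Theorem 1.* Integrating the first bound of Lemma 1 gives the upper bound. For the lower bound we assume only $n\ge2^d$, and we use a random polytope of the kind introduced by Nazarov [27].

Put $\varepsilon=n^{-2/d}\le1/4$ and $t=\sqrt{1-\varepsilon}$. For a unit vector $\theta$, the cap $\{x\in\mathbb B:\langle x,\theta\rangle>t\}$ lies in a ball of radius $\sqrt\varepsilon$, so its $\mu_{\mathbb B}$-measure is at most $1/n$. If $\theta$ is uniform, the cap contains a given point of norm $r\in(t,1]$ with probability
$$q(r)=c_d\int_0^{1-t^2/r^2}v^{(d-3)/2}(1-v)^{-1/2}\,dv .$$
On the shell $r^2\ge1-\varepsilon/d$ we have $1-t^2/r^2\ge\varepsilon(1-1/d)$, and hence $q(r)\ge q(1)/2$. This shell has measure at least $\varepsilon/4$.

Take $N=\lfloor1/(2q(1))\rfloor$ independent caps. Their union has measure at most $Nq(1)\le1/2$, and each point of the shell lies in exactly one of them with probability at least $1/16$. We can therefore fix the caps so that the sets $S_i$ of points lying only in the $i$th cap satisfy $\sum_i\mu_{\mathbb B}(S_i)\ge\varepsilon/64$.

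Consider the $2^N$ bodies obtained by removing a subfamily of the caps from $\mathbb B$. Suppose $K\subset K'$ differ only in whether cap $i$ is removed. Then
$$\int\mu_K^{\otimes n}\wedge\mu_{K'}^{\otimes n}\ge(1-2/n)^n\ge c,\qquad \int_{S_i}(\sqrt{\mu_K}-\sqrt{\mu_{K'}})^2\ge\mu_{\mathbb B}(S_i).$$
Assouad's lemma gives the lower bound $c\varepsilon$. ∎

*Proof of Corollary 1.* The lower bound follows from the preceding proof and the monotonicity of the minimax risk in $n$. For large $d$, the upper bound is Theorem 1 with $n=\lceil\max\{(C/\varepsilon)^{d/2},(C\log d)^d\}\rceil$. The finitely many remaining dimensions are covered by [11] after enlarging $C$. ∎

*Proof of Theorem 2.* Following [25], set $\phi=1\{h(\tilde f,f_0)>M\varepsilon/2\}$. By Lemma 1 and the triangle inequality, for large $M$ both $E_{f_0}\phi$ and $\sup_{f\in\mathcal F:\,h(f,f_0)>M\varepsilon}E_f(1-\phi)$ are at most $2e^{-4n\varepsilon^2}$. By Lemma 8.1 of [14],
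$$\int\prod_{i=1}^n\frac{f}{f_0}(X_i)\,d\Pi(f)\ge e^{-3n\varepsilon^2}$$
except with probability $1/(n\varepsilon^2)$. Fubini's theorem bounds the expected posterior mass by $2e^{-4n\varepsilon^2}+1/(n\varepsilon^2)+2e^{-n\varepsilon^2}$. ∎

*Proof of Theorem 3.* We first show that, for $R'\ge2$, the convex bodies $K\subset R'\mathbb B$ with $|K|\ge1/R'$ are covered by $\exp(C^d\log R')$ families of the form $x_0+\mathcal K(D)$.

Let $b$ be the barycentre of $K$ and $S=(K-b)\cap(b-K)$. By (F2), $K-b\subset dS$ and $|S|\ge2^{-d}/R'$. Since $S\subset2R'\mathbb B$, comparison with the volume of a slab shows that $S\supset(8R')^{-d}\mathbb B$. Fix a cubic grid with covering radius $(8R')^{-d}/20$, and let $x_0$ be a grid point nearest to $b$. Take a $1/20$-net of $S/2$ in the norm $\|\cdot\|_S$ with at most $21^d$ points, round these points to the grid, and let $D$ be their symmetric convex hull.

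Then $D\subset0.55S$ and $0.5S\subset D+0.1S$, so $0.4S\subset D$. It follows that $K-x_0\in\mathcal K(D)$. The pair $(x_0,D)$ is determined by at most $21^d+1$ grid points in $3R'\mathbb B$, and the logarithm of the number of grid points there is at most $Cd^2\log R'$. This proves the covering claim.

Now let $f\in\mathcal F_R$, $\varepsilon'=\varepsilon/8$ and $J=\lceil6d/\varepsilon'\rceil$. Put $K_j=\{f\ge e^{-j\varepsilon'}\|f\|_\infty\}$ and
$$f_1=\|f\|_\infty\sum_{j=1}^J\big(e^{-j\varepsilon'}-e^{-(j+1)\varepsilon'}\big)1_{K_j}=:\sum_{j=1}^Jw_j\mu_{K_j}.$$
Then $e^{-\varepsilon'}f-\min(f,e^{-6d}\|f\|_\infty)\le f_1\le f$. If $x_*$ is a mode, log-concavity gives $\sqrt{f(x)\|f\|_\infty}\le f((x+x_*)/2)$. The minimum therefore has integral at most $e^{-3d}2^d\le\varepsilon'$, and $\|f-f_1\|_1\le2\varepsilon'$.

Round each $w_j$ down to a multiple of $\varepsilon'/J$, at a total cost of at most $\varepsilon'$. For a layer that survives, $f\ge(\varepsilon'/J)\mu_{K_j}\ge C^{-d}\mu_{K_j}$. By (F3) and (F1), it follows that $K_j\subset R'\mathbb B$ and $|K_j|\ge1/R'$ with $R'=(CdR)^d$. Using the covering claim and Proposition 1, replace each such $\mu_{K_j}$ by a fixed representative within distance $\varepsilon'$.

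Since $J/\varepsilon'\le C^d$, this produces an $\varepsilon/2$-cover of the stated size. Moving its centres into $\mathcal F_R$ completes the proof. ∎

## 5 Technical results

### 5.1 Proof of Proposition 1

Fix $D$. For $K\in\mathcal K(D)$, define the convex function $u_K(x)=d(\|x\|_K-1)$. Then $K=\{u_K\le0\}$, and for $\lambda>0$,
$$|u_K(x)-u_K(x')|\le d\|x-x'\|_D,\qquad u_K(\lambda x)=\lambda u_K(x)+d(\lambda-1).\tag{3}$$

The following lemma describes the bodies that nearly contain a known reference body $A$. It is essential that the constant $a$ in its conclusion can be taken small. The proof is given in Section 5.2.

**Lemma 2.** *Fix $a\in(0,1/2]$ and $b\ge1$. Let $A=\lambda B$ with $B\in\mathcal K(D)$ and $1\le\lambda\le2$. Let $\eta,\delta,m\ge e^{-bd}$ with $\eta\le16$ and $\delta\le1/e$. Suppose that every $K$ in a family $\mathcal C\subset\mathcal K(D)$ satisfies*
$$\mu_A(u_K>-\eta)\le m,\qquad\int(u_K-\eta)_+^2\,d\mu_A\le\delta m\eta^2.\tag{4}$$
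*Then $\mathcal C$ can be partitioned into at most $\exp\{(C_{a,b}\,\eta^{-1}\log^2(1/\delta))^{d/2}\}$ classes such that, for all $K,K'$ in the same class,*
$$\int\big(u_{K'}-\max(u_K,-\eta)-a\eta\big)_+^2\,d\mu_A\le a\delta m\eta^2.\tag{5}$$

Call a family *$(\eta,\delta)$-tight* if $\int(u_{K'}-\eta)_+^2\,d\mu_K\le\delta\eta^3$ for all its members $K,K'$. We first obtain tight classes with constant $\eta$, and then halve $\eta$ repeatedly.

**Lemma 3.** *For $e^{-bd}\le\delta_0\le1/8$, the family $\mathcal K(D)$ can be partitioned into at most $\exp\{(C_b\log(d/\delta_0))^d\}$ classes that are $(4,\delta_0)$-tight.*

*Proof.* Let $\delta=c\,\delta_0/d^6$ with $c$ small, and write $K^-=(1-1/d)K=\{u_K\le-1\}$. We refine a partition in rounds. Each class carries a *core* $B\in\mathcal K(D)$ such that every member $K$ satisfies
$$\int_B(u_K-1)_+^2\,dx\le\delta|B|.\tag{6}$$
We measure progress by $z(K)=\log(|K^-|/|B\cap K^-|)$. Initially there is one class with core $D$. Then (6) holds trivially and $z(K)\le d\log5$.

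Consider a class with core $B$, and put $A=(1+1/d)B$. By (6), $|B\cap\{u_K\le2\}|\ge(1-\delta)|B|$. Contraction by the factor $(d-1)/(d+2)$ maps this set into $B\cap K^-$. Hence
$$|A\cap K^-|\ge|B\cap K^-|\ge e^{-5}|B|\ge e^{-6}|A|.\tag{7}$$
By (3) and (6), $\int(u_K-3)_+^2\,d\mu_A\le9\delta$. Apply Lemma 2 with $\eta=3$, $m=1$, $a=e^{-6}/324$ and $9\delta$ in place of $\delta$. Within each resulting subclass,
$$\int_A\big(u_{K'}-\max(u_K,-3)-\tfrac12\big)_+^2\,dx\le\tfrac14e^{-6}\delta|A|.\tag{8}$$
Choose a member $K^*$ of the subclass and give the subclass the core $B'=A\cap K^*\in\mathcal K(D)$. We have $u_{K^*}\le0$ on $B'$, and $|B'|\ge e^{-6}|A|$ by (7). Thus (8) for the pair $(K^*,K)$ shows that (6) holds for $B'$ with the same $\delta$.

For the pair $(K,K^*)$, the integrand in (8) is at least $1/4$ on $(A\cap K^-)\setminus K^*$. Together with (7), this gives
$$|B'\cap K^-|\ge(1-\delta)|A\cap K^-|.$$
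By the Brunn–Minkowski inequality, $r\mapsto\log|rB\cap K^-|$ is concave. It equals $\log|K^-|$ at $r=3d$, since $K\subset3dD\subset3dB$. Interpolating at $r=1+1/d$, we find that the new value of $z(K)$ is at most
$$\Big(1-\frac1{3d^2}\Big)z(K)+2\delta .$$

After $\lceil3d^2\log(1/\delta)\rceil$ rounds, every $K$ has $z(K)\le7d^2\delta$, and hence $|K^-\setminus B|\le7d^2\delta|K|$. Let $K,K'$ belong to the same final class. We have $u_{K'}\le3d^2$ on $K$, and $|B|\le e^5|K|$ by (7). Using (6) for $K'$,
$$\int_{K^-}(u_{K'}-1)_+^2\,dx\le\delta|B|+9d^4|K^-\setminus B|\le Cd^6\delta|K|.$$
Dilating by $d/(d-1)$ and using (3) yields $\int(u_{K'}-4)_+^2\,d\mu_K\le Cd^6\delta\le\delta_0$. Each round adds at most $(C_b\log(1/\delta))^d$ to the logarithm of the number of classes, which gives the stated count. ∎

**Lemma 4.** *There is a universal $C_2\ge2$ with the following property. If $e^{-bd}\le\eta\le4$ and $e^{-bd}\le\delta\le1/8$, then every $(\eta,\delta)$-tight subfamily of $\mathcal K(D)$ can be partitioned into at most $\exp\{(C_b\,\eta^{-1}\log^2(1/\delta))^{d/2}\}$ classes that are $(\eta/2,C_2\delta)$-tight.*

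*Proof.* Put $\lambda=1+2\eta/d$. For members $K,K'$, Markov's inequality gives
$$|K\setminus\lambda K'|\le\delta\eta|K|,\qquad\text{and hence}\qquad|K'|\ge e^{-3\eta}|K|.\tag{9}$$
Fix a member $K^*$ and let $A=\lambda K^*$. By (9), $|A|\le e^{5\eta}|K|$ and $|A\cap K|\ge e^{-6\eta}|A|$. Contracting $A\cap K$ by the factor $1-4\eta/d$ shows that
$$\mu_A(u_K\le-4\eta)\ge(1-4\eta)_+e^{-6\eta}\ge1-10\eta.$$
By (3) and tightness, also $\int(u_K-4\eta)_+^2\,d\mu_A\le4\delta\eta^3$.

We may therefore apply Lemma 2 with $4\eta$ in place of $\eta$, $m=10\eta$ and $a=1/8$. For $K,K'$ in the same subclass, since $u_K\le0$ on $K$,
$$\int_{A\cap K}(u_{K'}-\eta/2)_+^2\,dx\le20\delta\eta^3|A|\le20e^{20}\delta\eta^3|K|.$$
On $K\setminus A$, use $(u_{K'}-\eta/2)_+^2\le2(u_{K'}-\eta)_+^2+\eta^2/2$. By tightness and (9), the integral over this set is at most $3\delta\eta^3|K|$. ∎

*Proof of Proposition 1.* Put $\eta_k=2^{2-k}$, and let $k_*$ be the least $k$ with $\eta_k\le c\varepsilon$. Set $\delta_k=C_2^{k-k_*}/8$. Since $k_*\le Cd$, all these parameters are at least $e^{-bd}$ for a universal $b$.

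Apply Lemma 3 with $\delta_0$. The logarithm of the number of classes is at most
$$(C\log(d/\varepsilon))^d\le(C\log^2d+C/\varepsilon)^{d/2}.$$
Then apply Lemma 4 with $(\eta_k,\delta_k)$ for $k=0,\dots,k_*-1$. Since
$$\eta_k^{-1}\log^2(1/\delta_k)\le C2^k(k_*-k)^2\le C2^{k_*}\le C/\varepsilon,$$
these steps add at most $k_*(C/\varepsilon)^{d/2}$ to that logarithm.

The final classes are $(\eta_{k_*},1/8)$-tight. Within each of them, (9) gives
$$|K\setminus K'|\le|K\setminus\lambda K'|+(\lambda^d-1)|K'|\le C\eta_{k_*}|K|,$$
and likewise with $K$ and $K'$ exchanged. Hence $\|\mu_K-\mu_{K'}\|_1\le\varepsilon$ if $c$ is small enough. ∎

### 5.2 Proof of Lemma 2

We begin by constructing the diffusion. Let $\mu=e^{-W}dx$ be a probability measure on $\mathbb R^d$, with $W$ smooth and $\nabla^2W\succeq\kappa I$ for some $\kappa>0$. None of the estimates below depends on $\kappa$. Let $Z$ be uniform on $D$, put $U_0(y)=\log Ee^{\langle Z,y\rangle}$, and add a constant to obtain $U$ such that $\nu=e^{-U}dy$ is a probability measure. The gradient and Hessian of $U$ are the mean and covariance of a distribution on $D$, so
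$$\nabla U\in D,\qquad0\le\partial_e^2U\le\|e\|_{D^\circ}^2\quad\text{for all }e\in\mathbb R^d.\tag{10}$$

Let $\nabla\Phi$ be the Brenier map from $\mu$ to $\nu$. We use three known results.

* The map $\nabla\Phi$ is a smooth diffeomorphism of $\mathbb R^d$, since both densities are smooth and positive [8]. Its inverse is Lipschitz by Caffarelli's contraction theorem, since $\nabla^2U$ is bounded above and $\nabla^2W\succeq\kappa I$ [5, 7]. Thus $\tau=(\nabla^2\Phi)^{-1}$ is bounded and the Riemannian metric $\nabla^2\Phi$ is complete.
* The weighted manifold $(\mathbb R^d,\nabla^2\Phi,\mu)$ has nonnegative Bakry–Émery Ricci curvature, since $\mu$ and $\nu$ are log-concave [21].
* On a complete weighted manifold with this property, the heat semigroup $P_t=e^{tL}$ is Markov and symmetric in $L^2(\mu)$. With $\rho$ the Riemannian distance, it satisfies Wang's Harnack inequality ([30]; [2, Theorem 5.6.1]):
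$$(P_tF(x))^2\le P_t(F^2)(x')\,e^{\rho(x,x')^2/(2t)}.\tag{11}$$

Here the carré du champ and the generator are
$$\Gamma(F)=\langle\tau\nabla F,\nabla F\rangle,\qquad LF=\operatorname{tr}(\tau\nabla^2F)-\langle\nabla U(\nabla\Phi),\nabla F\rangle .$$
We write $Y_t$ for the associated diffusion. Its drift lies in $D$ by (10), which is the reason for our choice of $\nu$.

The next lemma is a one-sided version, for convex functions, of the reverse Poincaré inequality [2].

**Lemma 5.** *Let $u$ be convex with $|u(x)-u(x')|\le d\|x-x'\|_D$. At every point $x$ of differentiability and for every $t>0$,*
$$\sqrt{t\,\Gamma(u)(x)}\le C\Big(E_x\big(u(Y_t)-u(x)\big)_++td\Big).$$

*Proof.* Put $e=\nabla u(x)\in dD^\circ$ and $\gamma=\langle\tau e,e\rangle$, so that $\gamma(x)=\Gamma(u)(x)$. We start with a computation of Pogorelov type.

Let $\Psi$ be the Legendre transform of $\Phi$ and use the coordinates $y=\nabla\Phi$. Then $\tau=\nabla^2\Psi$ and $\gamma=\partial_e^2\Psi$, and the generator becomes $\operatorname{tr}(\tau^{-1}\nabla^2)-\langle\nabla W(\nabla\Psi),\nabla\rangle$. Differentiating $\log\det\nabla^2\Psi=W(\nabla\Psi)-U$ twice in the direction $e$ gives
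$$L\gamma=\|N\|_{HS}^2+\langle\nabla^2W(\nabla\Psi)\,\tau e,\tau e\rangle-\partial_e^2U\ge\|N\|_{HS}^2-d^2,$$
where $N=\tau^{-1/2}(\partial_e\tau)\tau^{-1/2}$. Moreover, $\Gamma(\gamma)=|N\tau^{1/2}e|^2\le\gamma\|N\|_{HS}^2$. Therefore
$$L\log(\gamma+td^2)=\frac{L\gamma}{\gamma+td^2}-\frac{\Gamma(\gamma)}{(\gamma+td^2)^2}\ge-\frac1t .$$
The function $\log(\gamma+td^2)$ is smooth and bounded. Itô's formula thus gives $E_x\log(\gamma(Y_r)+td^2)\ge\log(\gamma(x)+td^2)-1$ for $r\le t$. By Jensen's inequality,
$$E_x\Big(\int_0^t(\gamma(Y_r)+td^2)\,dr\Big)^{1/4}\ge c\,(t\gamma(x))^{1/4}.\tag{12}$$

Return to the original coordinates, and let $M$ be the martingale part of $\langle e,Y_r-x\rangle$. Its quadratic variation at time $t$ is $2\int_0^t\gamma(Y_r)\,dr$, and $|M_t-\langle e,Y_t-x\rangle|\le td$ by (10). The Burkholder–Davis–Gundy inequality with exponent $1/2$ and Doob's weak-type inequality give
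$$E_x\langle M\rangle_t^{1/4}\le CE_x\sup_{r\le t}|M_r|^{1/2}\le C(E_x|M_t|)^{1/2}.$$
With (12), this yields $\sqrt{t\gamma(x)}\le C(E_x|M_t|+td)$. Finally, $E_x|M_t|=2E_x(M_t)_+$, and $\langle e,Y_t-x\rangle\le u(Y_t)-u(x)$ by convexity. ∎

Let $Q_\Lambda$ be the spectral projection of $-L$ onto $[0,\Lambda]$. The saving in dimension comes from the division by $d$ in the following bound.

**Lemma 6.** *Let $b\ge1$ and suppose that the Borel set $A$ is covered by $e^{bd}$ translates of $D$. There is a set $\Omega\subset A$ with $\mu(A\setminus\Omega)\le e^{-bd}$ such that, as an operator on $L^2(\mu)$,*
$$\|1_\Omega Q_\Lambda\|_{HS}^2\le(C_b\Lambda/d)^{d/2}\qquad\text{for all }\Lambda\ge d.$$

*Proof.* Since $D\supset\frac34z+\frac14D$ for every $z\in D$, we have
$$\tfrac12\|y\|_{D^\circ}-d\log4\le U_0(y)\le\|y\|_{D^\circ}.$$
By scaling, $\nu(\|y\|_{D^\circ}>Md)\le16^de^{-Md/4}$. Take $M=4(b+\log16)$ and $\Omega=\{x\in A:\nabla\Phi(x)\in MdD^\circ\}$.

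By Milman's theorem on $M$-ellipsoids [28, Chapter 7], there is an invertible linear map $S$ such that $SD$ and $S^{-\top}(dD^\circ)$ are each covered by $C^d$ Euclidean balls of radius $\sqrt d$. Use Minty's parametrization $z(x)=Sx+S^{-\top}\nabla\Phi(x)$. Bounding the distance by the length of a straight segment,
$$\rho(x,x')^2\le\langle\nabla\Phi(x)-\nabla\Phi(x'),x-x'\rangle\le\tfrac14|z(x)-z(x')|^2 .$$

Let $T=d/\Lambda\le1$. The set $z(\Omega)$ is covered by $C_b^d$ balls of radius $(1+M)\sqrt d$, and hence by $(C_b/T)^{d/2}$ balls of radius $\sqrt{Td}$. So $\Omega$ splits into that many cells $\Omega_i$ of $\rho$-diameter at most $\sqrt{Td}$.

Averaging (11) over $x'\in\Omega_i$ gives $(P_TF(x))^2\le e^{d/2}\|F\|_2^2/\mu(\Omega_i)$ for $x\in\Omega_i$. Taking the supremum over $\|F\|_2\le1$ and integrating over $x\in\Omega$,
$$\|1_\Omega P_T\|_{HS}^2\le e^{d/2}(C_b/T)^{d/2}.$$
It remains to note that $1_\Omega Q_\Lambda=1_\Omega P_T\,e^{-TL}Q_\Lambda$ and $\|e^{-TL}Q_\Lambda\|\le e^d$. ∎

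*Proof of Lemma 2.* In this proof, constants may depend on $a$ and $b$. Put $F_K=(u_K/\eta+1)_+$. For a pair $K,K'$, set
$$H=F_{K'}-F_K,\qquad G=(H-a)_+.$$
Then (5) follows from $\int G^2d\mu_A\le a\delta m$.

Let $\mu$ have density proportional to $e^{-\kappa|x|^2}(1_A*\varphi_\kappa)(x)$, where $\varphi_\kappa$ is the $N(0,\kappa I)$ density. This measure is of the form considered above. As $\kappa\to0$ we have $\int(1+|x|^4)\,d|\mu-\mu_A|\to0$, while $|u_K|\le d(1+\|\cdot\|_D)$ uniformly in $K$. We may therefore fix $\kappa$ so small that (4) holds for $\mu$ with doubled right-hand sides, and that it suffices to prove
$$\int G^2\,d\mu\le a\delta m/2.\tag{13}$$
Norms and inner products now refer to $\mu$. From (4) and $A\subset6dD$, we obtain $\|F_K\|_2\le5\sqrt m$ and $\|F_K\|_4\le e^{Cd}$.

We first bound the gradient. If $u_K(x)>-\eta$, then $(u_K(Y_t)-u_K(x))_+\le2\eta+(u_K(Y_t)-\eta)_+$. Lemma 5 with $t=\eta/d$ gives, almost everywhere,
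$$\sqrt{\Gamma(F_K)}\le C\sqrt{d/\eta}\,\Big(1_{\{u_K>-\eta\}}+P_t(u_K/\eta-1)_+\Big).$$
Consequently, for $\sigma=C\sqrt{d/\eta}$, there are a set $E$ and a function $q\ge0$ such that
$$\sqrt{\Gamma(H)}\le\sigma(1_E+q),\qquad\mu(E)\le4m,\qquad\|q\|_2^2\le2\delta m.\tag{14}$$
Put $\omega=a/24$, $\ell=\log(1/\delta)\ge1$ and $s=\omega^2/(\sigma^2\ell)$.

We next construct a partition such that, within each class,
$$\|P_sH\|_2^2\le\omega\delta m.\tag{15}$$
Write $\zeta=\sqrt{\omega\delta m}/3$. A volume argument shows that $A$ is covered by $30^d$ translates of $D$. Applying Lemma 6 with a large enough constant, and taking $\kappa$ small enough, we obtain $\Omega$ with $\mu(\Omega^c)^{1/4}\|H\|_4\le\zeta$ for all pairs $K,K'$. Take $\Lambda=C\ell/s\ge d$ with $C$ so large that $10\sqrt m\,e^{-s\Lambda}\le\zeta$. Then
$$\|P_sH\|_2\le\|1_{\Omega^c}P_sH\|_2+\|(I-Q_\Lambda)P_sH\|_2+\|1_\Omega Q_\Lambda P_sH\|_2\le2\zeta+\|1_\Omega Q_\Lambda P_sH\|_2 .$$

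A contraction $V$ has at most $4\|V\|_{HS}^2/\vartheta^2$ singular values above $\vartheta/2$. The image of the unit ball under $V$ therefore has a $\vartheta$-cover of log-cardinality at most $4\|V\|_{HS}^2\vartheta^{-2}\log(1+4/\vartheta)$. Apply this to $V=1_\Omega Q_\Lambda$ with $\vartheta=\zeta/(10\sqrt m)$, and group the bodies according to the ball containing $VP_sF_K/(5\sqrt m)$. This gives (15). By Lemma 6 and $\delta\ge e^{-bd}$, the logarithm of the number of classes is at most
$$(C\Lambda/d)^{d/2}\le(C\ell^2/\eta)^{d/2}.$$

It remains to deduce (13). The Lipschitz function $H$ lies in the domain of the Dirichlet form, so
$$\|G\|_2^2+a\|G\|_1=\langle H,G\rangle=\langle P_sH,G\rangle+\int_0^s\!\!\int\Gamma(H,P_rG)\,d\mu\,dr.\tag{16}$$
By (15), the first term on the right is at most $\omega\delta m+\|G\|_2^2/4$. We split the second according to (14). Since $\int_0^s\int\Gamma(P_rG)\,d\mu\,dr\le\|G\|_2^2/2$, the part involving $q$ is at most
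$$\sigma\sqrt{s/2}\,\|q\|_2\|G\|_2\le\omega\big(\delta m+\|G\|_2^2\big).$$

For the part involving $E$, let $\psi(v)=(v+\delta)\log(1+v/\delta)-v$ for $v\ge0$. Then $\psi''(v)=1/(v+\delta)$ and $0\le\psi(v)\le\ell v+v^2$. Differentiating $\int\psi(P_rG)\,d\mu$ in $r$ shows that
$$\int_0^s\!\!\int\frac{\Gamma(P_rG)}{P_rG+\delta}\,d\mu\,dr\le\ell\|G\|_1+\|G\|_2^2 .$$
Also, $\int_E(P_rG+\delta)\,d\mu\le\|G\|_1+4\delta m$. By the Cauchy–Schwarz inequality and $\sigma\sqrt{s\ell}=\omega$,
$$\sigma\int_0^s\!\!\int_E\sqrt{\Gamma(P_rG)}\,d\mu\,dr\le\omega\big(\|G\|_1+\|G\|_2^2+4\delta m\big).$$

Substituting these bounds into (16) and using $\omega\le a$ gives $(3/4-2\omega)\|G\|_2^2\le6\omega\delta m$. Hence $\|G\|_2^2\le12\omega\delta m=a\delta m/2$, which is (13). ∎
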